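\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\uG}{\underline G}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\title{Eigenvalue fluctuations at the mobility edge\\ of critical Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

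\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the Erd\H{o}s--R\'enyi graph with mean degree $b\log N$. For $b<b_*=1/(\log4-1)$, its delocalized bulk is surrounded by polynomially many eigenvalues created by vertices of large degree. For $\frac23b_*<b<b_*$ we find the joint limiting law of the eigenvalues where these two phases meet. The bulk ends at an explicit random energy with Airy$_1$ statistics on the scale $N^{-2/3}$. It is followed by a gap of order $N^{-2(1-b/b_*)}/\log N$, and then by an independent Poisson process with explicit intensity. In particular, the Tracy--Widom law persists inside the spectrum after it has failed for the extreme eigenvalues.
\end{abstract}

\section{Introduction and statements of results}

Join each pair among $N$ vertices independently with probability $p$, and let $\cA$ be the adjacency matrix of the resulting graph. We write
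\[
d=Np,\qquad q=\sqrt d,\qquad \cH=\cA/q,
\]
so that the spectrum of $\cH$ follows the semicircle law on $[-2,2]$ when $d\to\infty$.

For $d\ge N^\varepsilon$, the eigenvalue fluctuations have two sources. Sparsity moves the eigenvalues together by a Gaussian amount, both in the bulk \cite{He} and at the edge \cite{HLY,HK}. When a suitable random shift is subtracted, the extreme eigenvalues have Tracy--Widom fluctuations. This was proved in \cite{HY}, following \cite{EKYY,LS,HLY,Lee}. For regular graphs of fixed degree the Tracy--Widom law was obtained in \cite{HMY}.

The picture changes on the critical scale $d=b\log N$. Set
\[
b_*=\frac1{\log 4-1},\qquad \gamma=1-\frac b{b_*}.
\]
If $b<b_*$, then $N^{\gamma+o(1)}$ vertices have degree above $2d$, and such vertices create eigenvalues outside $[-2,2]$ \cite{ADK1,TY}. The eigenvectors are delocalized inside the bulk and semilocalized outside it \cite{ADK2,ADK3}, and the extreme eigenvalues have Poisson statistics \cite{ADK4}. For $b$ close to $b_*$, the localized phase reaches the boundary of the bulk \cite{ADK5}. Following these works, we call this boundary the mobility edge. They do not describe the eigenvalues at the transition itself, which is marked as an unanalysed region in the phase diagram of \cite{ADK3}.

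In this paper we determine these eigenvalues. The location of the transition is random, and is given as follows.

\begin{definition}[Pruned graph]\label{def}
Fix a small $\kappa>0$ and let $\hat d=\lfloor(2-\kappa)d\rfloor$. A \emph{hub} is a vertex of degree larger than $\hat d$, and $V$ is the set of hubs. Let $A$ be obtained from $\cA$ by deleting all edges that meet $V$, and let $H=A/q$. We denote by $qL$ the spectral radius of the universal cover of $A$, maximized over the connected components.
\end{definition}

We also need the deterministic normalization
\[
\nu=\frac{Nd}{\sqrt\pi}\sum_{n\ge0}\frac{e^{-d}d^n}{n!}\,e^{-(n-2d-4)^2/4}\asymp N^\gamma\sqrt{\log N}.
\]
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the edge limit of the GOE. Let $\mathfrak p_1<\mathfrak p_2<\cdots$ be an independent Poisson process of unit intensity on $(0,\infty)$.

\begin{theorem}[Main result]\label{main}
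Fix $b\in(\frac23b_*,b_*)$, let $d=b\log N$, and let $\kappa>0$ be a small enough constant. Denote by $\mu_1^-\ge\mu_2^-\ge\cdots$ the eigenvalues of $\cH$ that are at most $L+N^{-\gamma-1/3}$, and by $\mu_1^+\le\mu_2^+\le\cdots$ the remaining ones. Then $L=2+1/d+o(1/d)$ with probability $1-o(1)$, and for every fixed $k$,
\[
\Big(N^{2/3}(\mu_j^--L),\ \nu\sqrt{\mu_j^+-L}\Big)_{j\le k}\overset{d}{\longrightarrow}(\mathfrak a_j,\mathfrak p_j)_{j\le k}.
\]
\end{theorem}

Thus the Tracy--Widom law holds for the eigenvalue $\mu_1^-$, although polynomially many eigenvalues lie above it. The two phases are separated by a gap, whose law is given by
\[
\P\big(\nu^2(\mu_1^+-\mu_1^-)>t\big)\longrightarrow e^{-\sqrt t}.
\]
The very next eigenvalues are already Poisson, so no intermediate statistics appear at the transition.

The condition $b>\frac23b_*$ means $\gamma<1/3$. A hub acts on the pruned graph like a spike of rank one, and the critical window of a spike has width $N^{-1/3}$ \cite{BBP}. Near the critical value, the strengths of these spikes have spacing $1/\nu$. Accordingly, the gap in Theorem \ref{main} shrinks to the Airy scale as $b\downarrow\frac23b_*$. We expect the Airy statistics to fail for $b<\frac23b_*$, but we prove nothing in that range.

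The proof has two main difficulties. The first is to locate the edge of the pruned graph with precision $o(N^{-2/3})$. The random corrections of \cite{He,HK,Lee,HY} come from expansions in $1/q$, and a bounded number of terms now gives only logarithmic precision. We instead compare the Green function with the exact solution of Aomoto's equations on the universal cover \cite{Ao,GK}. Resampling one edge at a time then gives the microscopic loop equations, and these identify the limit by a theorem of Bourgade and Huang \cite{BH}. The use of loop equations for sharp moment bounds follows \cite{BMP}.

The second difficulty is that the strength of a hub is a sum of only $O(\log N)$ discrete variables, while we need its law on scales close to $N^{-1/3}$. We prove a local limit theorem on these scales by induction. The idea of iterating an anticoncentration bound along the tree recursion is from \cite{ADK5}. Here the iteration has to preserve a bounded density at every step.

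Section \ref{sec2} collects the tools. In Section \ref{sec3} we deduce Theorem \ref{main} from three propositions, which are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}. Appendix \ref{app} contains the a priori estimates.

\subsection*{Conventions}
The constants $c,C>0$ may depend on $b$, $\kappa$ and other fixed parameters. A statement holds \emph{with very high probability} if for each fixed $K$ it holds with probability at least $1-N^{-K}$, with constants that may depend on $K$. Note that $d=N^{o(1)}$ and $C^{\log N/\log d}=N^{o(1)}$.

\section{Preliminaries}\label{sec2}

Set
\[
\theta=N^{-1/3},\qquad \tau=\tfrac1{100}\min\{\gamma,\tfrac13-\gamma\},\qquad r=\lceil\log N/\log d\rceil .
\]
For fixed $a>1$, a vertex has degree at least $ad$ with probability $N^{-b(a\log a-a+1)+o(1)}$. We take $\kappa$ so small that the expected number of vertices of degree at least $\hat d$ is at most $N^{\gamma+\tau/2}$.

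Brackets denote averages over all indices: $\av v=N^{-1}\sum_iv_i$ and $\av{X_{ij}}=N^{-2}\sum_{i,j}X_{ij}$. We write $\|v\|=\av{|v|^2}^{1/2}$, while $|v|_1$ and $|v|_2$ are the unnormalized norms. Vectors are multiplied entrywise. The relation $k\sim i$ means adjacency in $A$. We set $S=A/d$, $\alpha=S\one$ and $\mathbf e=N^{-1/2}\one$, so that $\alpha_i\le2-\kappa$. A superscript $(i)$ means that the edges at $i$ are deleted. Finally,
\[
G=(z-H)^{-1},\qquad \bG=(G_{ii})_i,\qquad \uG=\av\bG,\qquad \lambda_G=z-\uG .
\]

The edges of $A$ are not independent, and we use two substitutes for independence. First, deleting an edge of $A$ from $\cA$ does not change $V$. Hence for $i\ne j$ and any function $F$,
\begin{equation}\label{add}
\E\,A_{ij}F(\cA)=\frac p{1-p}\,\E\,\one\big(\cA_{ij}=0,\ \deg_\cA i<\hat d,\ \deg_\cA j<\hat d\big)F(\cA+ij).
\end{equation}
Second, given $V$, the edges meeting $V$, and $A^{(i)}$, the $i$th row of $A$ is a product measure conditioned on a decreasing event. By Harris' inequality it is dominated by independent Bernoulli$(p)$ variables. So if $a_k\in[0,C]$ and $\mathcal B\subset\{1,\dots,N\}$ depend only on $A^{(i)}$, with $\av a\le C/q$ and $|\mathcal B|\le CN^{1-\tau/2}$, then Chernoff's bound gives
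\begin{equation}\label{row}
\frac1d\sum_{k\sim i}a_k\le(\log d)^{-1/2},\qquad |\{k\in\mathcal B:k\sim i\}|\le C
\end{equation}
with very high probability.

The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{graph}
The following hold with very high probability.
\begin{enumerate}
\item[(i)] All degrees of $\cA$ are at most $Cd$, and at most $N^{\gamma+\tau}$ of them are $\ge\hat d$.
\item[(ii)] The operator norm of $S-\mathbf e\mathbf e^*$ is at most $C/q$.
\item[(iii)] The empirical law of $q(\alpha_i-1)$ converges to $\mathcal N(0,1)$ together with its first four moments, and $\av\alpha=1+o(1/d)$.
\item[(iv)] For each $\ell\le r$, at most $N^\tau d^\ell$ vertices start a closed non-backtracking walk in $A$ of positive length at most $\ell$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Weak local law]\label{weak}
There is $\delta>0$ such that, with very high probability,
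\[
|G_{ij}|\le C,\qquad |G_{ii}|\ge c,\qquad |\lambda_G-1|\le C(|z-2|+1/q)^{1/2},\qquad |\im G_{ii}|\le CN^\tau|\im\uG|
\]
for all $i,j$ and all $z$ with $|\re z-2|\le\delta/2$ and $N^{-1+\tau}\le|\im z|\le\delta$.
\end{lemma}

A Nevanlinna function is called \emph{particle-generated} if the measure in its integral representation is a locally finite sum of unit point masses. It is extended to the lower half-plane by reflection.

\begin{theorem}[{\cite[Theorem 1.11]{BH}}, $\beta=1$]\label{BHthm}
Let $s$ be a random particle-generated Nevanlinna function with finite moments of all orders. Suppose that for all $n\ge0$ and $\omega,\omega_1,\dots,\omega_n\in\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
\E\bigg[\big(s(\omega)^2+s'(\omega)-\omega\big)\prod_{l}s(\omega_l)+2\sum_{l}\partial_{\omega_l}\frac{s(\omega)-s(\omega_l)}{\omega-\omega_l}\prod_{l'\ne l}s(\omega_{l'})\bigg]=0.
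\end{equation}
Then the poles of $s$ form the Airy$_1$ point process.
\end{theorem}

\section{Proof of the main result}\label{sec3}

Let $f(x)=\frac d2(\sqrt{1+4x/d}-1)$, so that $f+f^2/d=x$. The diagonal Green function of the universal cover solves Aomoto's equations \cite{Ao}
\begin{equation}\label{aomoto}
zg_i=1+\frac1d\sum_{k\sim i}f(g_ig_k).
\end{equation}
Our first proposition continues this solution through its branch point.

\begin{proposition}\label{tree}
With very high probability there is an analytic family $g(\lambda)\in\mathbb C^N$, defined on a fixed complex neighbourhood of $[1,6]$ and positive for real $\lambda$, which solves \eqref{aomoto} with $z=z_A(\lambda):=\lambda+\av{g(\lambda)}$. It satisfies $c\le|g_i|\le C$ and
\begin{equation}\label{gexp}
\big\|g-\lambda^{-1}-\lambda^{-3}(\alpha-1)\big\|\le C/d,\qquad z_A(\lambda)=\lambda+\lambda^{-1}+\lambda^{-5}/d+o(1/d).
\end{equation}
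The function $z_A$ has a unique critical point $\lambda_c$ near $1$, and $z_A(\lambda_c)=L$.
\end{proposition}

By \eqref{gexp} and Cauchy's estimates,
\begin{equation}\label{Lexp}
L=2+\frac1d+o(1/d),\qquad \bar g:=\av{g(\lambda_c)}=1-\frac3{2d}+o(1/d).
\end{equation}
We write $z=L+\theta^2\omega$, and let $L+\theta^2x_k$ be the eigenvalues of $H$. Define
\[
s(\omega)=\frac{\lambda_G-\lambda_c}\theta=\frac{L-\lambda_c}\theta+\theta\omega+\sum_k\frac1{x_k-\omega}.
\]
For any fixed $C_0\ge1$, let $\mathbf D=\{\omega:\ C_0^{-1}\le|\im\omega|\le C_0,\ -C_0\le\re\omega\le N^{2/3-\gamma}\}$.

\begin{proposition}\label{pruned}
(i) The functions $s$ are tight for locally uniform convergence, and the poles of every limit point form the Airy$_1$ process. The probability that $H$ has an eigenvalue in $[L+K\theta^2,L+N^{-\gamma}]$ is at most $C/K+o(1)$.

(ii) There is an event $\Omega$ of probability $1-o(1)$, and for each $\omega\in\mathbf D$ a variable $Y\ge1$ with $\E\one_\Omega Y\le C$, such that on $\Omega$
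\[
\av{|G_{ij}|^2}+\|\bG-g(\lambda_G)\|^2\le\theta^2|\omega|^{1/3}Y,\quad |\im s|\le|\omega|^{-1/6}Y,\quad |(1+o(1))s^2-\omega|\le|\omega|^{1/3}Y.
\]
\end{proposition}

Given $A$, let $\Sigma_n$ be the sum of $g_k(\lambda_c)$ over $n$ independent uniform vertices $k$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation over such samples.

\begin{proposition}[Local limit theorem]\label{llt}
With probability $1-o(1)$, the graph $A$ has the following property. Let $d/10\le n\le10d$, and let $\cJ$ be an interval at distance $j$ from $n\bar g$ with $N^{-1/3+3\tau}\le|\cJ|\le1$. Then
\begin{equation}\label{llt1}
\mathbf P(\Sigma_n\in\cJ)\le C|\cJ|\,e^{-cj\log(1+j)}.
\end{equation}
If in addition $n/d\to2$ and $|\cJ|\to0$, then
\begin{equation}\label{llt2}
\mathbf P(\Sigma_n\in\cJ)=|\cJ|\big((4\pi)^{-1/2}e^{-j^2/4}+o(1)\big).
\end{equation}
\end{proposition}

In the rest of this section we prove Theorem \ref{main} from these propositions.

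\subsection{The hubs}
The expected number of edges inside $V$ is at most $N^{2\gamma+2\tau-1}$, so we may condition on there being none. Condition also on $A$ and $V$. The rows of the hubs are then independent Bernoulli vectors on $V^c$, conditioned on two events: each has more than $\hat d$ entries, and no vertex of $V^c$ gets degree above $\hat d$.

Without the second conditioning, the $O(d|V|)$ endpoints are, with probability $1-o(1)$, distinct and outside any given set of $N^{\gamma+\tau}$ vertices. So the second event has probability $1-o(1)$. Up to $o(1)$ in total variation, we may therefore use the following model. The hubs are independent, the hub $x$ has degree $n_x\in(\hat d,10d]$, and its neighbours $k_{x1},\dots,k_{xn_x}$ are independent uniform vertices. By Chebyshev's inequality $|V|=(1+o(1))\E|V|$ with probability $1-o(1)$, and then
\begin{equation}\label{sizes}
|V|\,\mathbf P(n_x=n)=(1+o(1))Ne^{-d}d^n/n!\qquad(\hat d<n\le10d).
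\end{equation}

Define
\[
D_x(\lambda)=L-\frac1d\sum_ag_{k_{xa}}(\lambda),\qquad D_x=D_x(\lambda_c).
\]
By \eqref{Lexp}, $dL/\bar g=2d+4+o(1)$. The weights \eqref{sizes} are at most $C3^{|n-2d|}$ times their value at $\lfloor2d\rfloor$, and \eqref{llt1} decays faster than any exponential. Dominated convergence and \eqref{llt2} thus give
\[
|V|\,\mathbf P(D_x\in\cJ)=(1+o(1))\,\nu|\cJ|/2
\]
for intervals $\cJ\subset[-N^{-\gamma/2},N^{-\gamma/2}]$ of length at least $N^{-\gamma-\tau}$. Hence, conditionally on $(A,V)$,
\begin{equation}\label{poisson}
\sum_{x\in V}\delta_{-\nu D_x/2}\ \text{ converges to a Poisson process of unit intensity on }\mathbb R.
\end{equation}

The Schur complement of $z-\cH$ on $V$ is
\[
M_{xy}(z)=z\delta_{xy}-\frac1d\sum_{a,a'}G_{k_{xa}k_{ya'}}(z).
\]
We show that it is essentially diagonal.

\begin{lemma}\label{offdiag}
Let $z$, a real $\lambda$ near $1$, and a real $u$ depend only on $A$. Put
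\[
e_x=\max\{|D_x+u|,N^{-\gamma-\tau}\},\qquad \cK_{xy}=\frac{M_{xy}(z)-\delta_{xy}D_x(\lambda)}{\sqrt{e_xe_y}},
\]
and $\sigma^2=\av{|G_{ij}|^2}+\|\bG-g(\lambda)\|^2+|z-L|^2$. Then
$\mathbf E\big[\sum_x|\cK_{xx}|+\|\cK\|_{\rm HS}\big]\le N^{\gamma+2\tau}\sigma$.
\end{lemma}

\begin{proof}
Condition on the degrees $n_x$. The numerator of $\cK_{xy}$ is a sum of $O(d^2)$ terms. Each depends on at most two samples and has mean square at most $\sigma^2$. Given these two samples, \eqref{llt1} applied to the other samples gives $\mathbf Ee_x^{-1}\le Cd\log N$ and $\mathbf Ee_x^{-2}\le CdN^{\gamma+\tau}$. Therefore
\[
\mathbf E\sum_x|\cK_{xx}|\le d^C|V|\sigma,\qquad \mathbf E\|\cK\|_{\rm HS}^2\le d^C\sigma^2\big(|V|^2+|V|N^{\gamma+\tau}\big).
\]
The claim follows since $|V|\le N^{\gamma+\tau}$.
\end{proof}

\subsection{The Airy scale}\label{sec32}
Let $\omega$ range over a compact subset of the upper half-plane, and apply Lemma \ref{offdiag} with $\lambda=\lambda_c$ and $u=0$. Proposition \ref{pruned} (ii) gives $\sigma^2\le C\theta^2Y$, and $N^{\gamma+2\tau}\theta\to0$. The function $\sum_x|\cK_{xx}|+\|\cK\|_{\rm HS}$ is subharmonic in $\omega$. After integrating its bound over $\omega$, we see that it tends to zero locally uniformly, in probability.

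By \eqref{poisson}, $e_x=|D_x|$ for all $x$ with probability $1-o(1)$. Thus
\[
\frac{\det(z-\cH)}{\det(z-H|_{V^c})\prod_xD_x}=\det\big(1+\operatorname{diag}(\operatorname{sgn}D_x)\cK\big)\longrightarrow1 .
\]
Take the logarithmic derivative in $\omega$. It shows that $s$ changes by $o(1)$ if the $x_k$ are replaced by the rescaled eigenvalues of $\cH$; the $|V|$ zero eigenvalues of $H$ contribute only $O(|V|\theta^2)$. So the rescaled eigenvalues of $\cH$ and of $H$ converge vaguely, jointly, to the same Airy$_1$ process.

\subsection{The Poisson scale}
Fix $K\ge2$ and $t>0$. We work on the event that $H$ has no eigenvalue in $[L+(K-1)\theta^2,L+N^{-\gamma}]$. Let $E=L+\theta^2v$, where $v=K$ or $v=(t/\nu\theta)^2$, and let $z=E+\mathrm i\theta^2$. Since $E$ is at distance at least $\theta^2$ from the spectrum of $H$, the spectral decomposition and Lemma \ref{weak} give
\[
\av{|G_{ij}(E)|^2}\le2\av{|G_{ij}(z)|^2},\qquad |G_{ii}(E)-G_{ii}(z)|\le CN^\tau\theta\im s(v+\mathrm i),
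\]
and $|s(v)-s(v+\mathrm i)|\le C\im s(v+\mathrm i)$.

Apply Lemma \ref{offdiag} at $E$, with $\lambda=\lambda_G(E)$ and $u=2\sqrt{E-L}$. By Proposition \ref{pruned} (ii),
\[
\sigma\le CN^\tau\theta v^{1/6}Y+\theta^2v .
\]
Since $v\le N^{2/3-2\gamma}$, we get $N^{\gamma+2\tau}\sigma\to0$, and so $\|\cK\|_{\rm HS}\to0$ in probability.

Next we claim that, in probability,
\begin{equation}\label{ratio}
\max_{x\in V}\Big|\frac{D_x(\lambda)}{D_x+u}-1\Big|\to0 .
\end{equation}
By \eqref{poisson}, $\nu\min_x|D_x+u|$ is bounded away from zero in probability. For $v=K$ this suffices, because $u$ and $\lambda-\lambda_c$ are of order $\theta\ll1/\nu$.

For the other value of $v$, Proposition \ref{pruned} (ii) gives $s(v)^2=(1+o(1))v$, and the same at $v/4$. As $s$ is increasing on $[v/4,v]$, this forces $s(v)>0$. Hence $\lambda-\lambda_c=(1+o(1))t/\nu$. Moreover $\|g(\lambda_c)-1\|+\|g'(\lambda_c)+1\|\le C/q$. Chernoff's bound, as in \eqref{row}, gives uniformly in $x$
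\[
D_x=2-n_x/d+o(1),\qquad D_x'(\lambda_c)=n_x/d+o(1).
\]
Thus $D_x(\lambda)-D_x-u=(o(1)+O(|D_x|))/\nu$, and \eqref{ratio} follows.

By \eqref{ratio} and Sylvester's law of inertia, $M(E)$ has exactly $|\{x:D_x+u<0\}|$ negative eigenvalues, with probability $1-o(1)$. This is also the number of eigenvalues of $\cH$ above $E$ minus that of $H$, by additivity of inertia under Schur complements. Subtracting the counts for the two values of $v$, we find
\begin{equation}\label{count}
\big|\{\text{eigenvalues of $\cH$ in }(L+K\theta^2,\,L+t^2/\nu^2]\}\big|=\big|\{x:0<-\nu D_x/2\le t\}\big|
\end{equation}
with probability at least $1-C/K-o(1)$, simultaneously for any finitely many $t$.

Now $\theta^2\ll N^{-\gamma-1/3}\ll\nu^{-2}$. Taking $t$ small in \eqref{count} shows that $\cH$ has no eigenvalue in $(L+K\theta^2,L+N^{-\gamma-1/3}]$ with probability at least $1-C/K-o(1)$. Letting $K\to\infty$, the vague convergence of Section \ref{sec32} gives the limit of the $\mu_j^-$, while \eqref{count} and \eqref{poisson} give that of the $\mu_j^+$. The two limits are independent, because the first is determined by $A$ and \eqref{poisson} holds conditionally on $A$. This proves Theorem \ref{main}.

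\section{Proof of Proposition \ref{tree}}\label{sec4}

\subsection{Construction of the solution}
For $g$ in a bounded subset of $\ell^\infty$, set
\[
\zeta_{ki}=\frac{f(g_ig_k)}{g_i}=g_k-\frac{g_ig_k^2}d+O(d^{-2}),\qquad T(g)_i=\frac1d\sum_{k\sim i}\zeta_{ki}-\av g .
\]
With $\lambda=z-\av g$, equation \eqref{aomoto} reads $g=1/(\lambda-T(g))$. Using $f+f^2/d=x$, it implies the cavity equations
\begin{equation}\label{cavity}
\frac1{g_i}=z-\frac1d\sum_{k\sim i}\zeta_{ki},\qquad \frac1{\zeta_{il}}=z-\frac1d\sum_{k\sim i,\,k\ne l}\zeta_{ki}\quad(l\sim i).
\end{equation}
By Lemma \ref{graph} (ii),
\begin{equation}\label{contr}
\|T(g)\|\le C/q,\qquad \|T(g)-T(g')\|\le Cq^{-1}\|g-g'\|.
\end{equation}

Let $\lambda$ be within $\kappa/100$ of $[1,6]$; we shrink this neighbourhood slightly whenever we use Cauchy's estimates. Let $\Pi$ be the projection of $\mathbb C$ onto $\{\re\ge\kappa/4\}$. By \eqref{contr}, the map $g\mapsto1/\Pi(\lambda-T(g))$ is a contraction on $\{\max_i|g_i|\le4/\kappa\}$. We define $g(\lambda)$ as its fixed point. It satisfies $\|g-1/\lambda\|\le C/q$.

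Call a graph with degrees at most $\hat d$ \emph{tame} if it satisfies (ii)--(iv) of Lemma \ref{graph} and
\begin{equation}\label{tame}
\sup_\lambda\max_i\frac1d\sum_{k\sim i}|g_k(\lambda)-1/\lambda|\le C(\log d)^{-1/2}.
\end{equation}
With very high probability, $A$ and all $A^{(i)}$ are tame. Indeed, the contractions of $A$ and $A^{(i)}$ differ by $O(1)$ in $|\cdot|_2$, so $|g-g^{(i)}|_2\le C$. Replacing $g$ by $g^{(i)}$ therefore changes any of the sums in \eqref{tame} by $O(1/q)$. Now apply \eqref{row} to $a_k=|g^{(i)}_k-1/\lambda|$. A polynomial net in $\lambda$ suffices, since $|g(\lambda)-g(\lambda')|_2\le C\sqrt N|\lambda-\lambda'|$.

For a tame graph, $\lambda-T(g)_i=\lambda-(\alpha_i-1)/\lambda+o(1)$ is bounded and has real part at least $\kappa/2$. So the projection is inactive and $g$ solves \eqref{aomoto}. It is positive for real $\lambda$, and analytic by the implicit function theorem.

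To prove \eqref{gexp}, note that $T=T(g)$ is bounded and $\|T-(\alpha-1)/\lambda\|\le C/d$. Hence $\av{|T|^4}\le C/d^2$. The expansion
\[
g=\lambda^{-1}+\lambda^{-2}T+\lambda^{-3}T^2+O(|T|^3)
\]
gives the first claim. It also gives the second, because $\av{T^2}=\lambda^{-2}/d+o(1/d)$ and
\[
\av T=\av{(\alpha-1)g}-\lambda^{-3}/d+o(1/d)=o(1/d).
\]
In particular $z_A$ is strictly convex on the real axis and has a unique critical point $\lambda_c$ near $1$, which is real.

\subsection{Stability}
From now on the graphs are tame, and $w=-g'/g$, where the prime is $\partial_\lambda$. By Cauchy's estimates, $|w_i|\le C$ and $\|w-1/\lambda\|\le C/q$.

\begin{lemma}\label{stab}
Let $\max_i|v_i|\le C$. Set $y=v-g(\lambda)$ and $\cE_i=(\lambda+\av v)v_i-1-\frac1d\sum_{k\sim i}f(v_iv_k)$. Then
\[
\|y\|\le C\|\cE\|,\qquad \av y=\av{w\cE}+O(\|\cE\|^2/q).
\]
\end{lemma}

\begin{proof}
We have $y/g=\cE+v\,(T(v)-T(g))$, so the first claim follows from \eqref{contr}.

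Let $\mathcal L$ be the linearization at $g$ of the left side minus the right side of \eqref{aomoto}, with $z=z_A(\lambda)$ held fixed. Since $f'=1+O(1/d)$ and $f''=O(1/d)$,
\[
\cE=\av yv+\mathcal Ly-y\,Sy+\mathcal R,\qquad\av{|\mathcal R|}\le C\|y\|^2/d .
\]
The matrix $\mathcal L\operatorname{diag}(g)$ is symmetric, and differentiating \eqref{aomoto} gives $\mathcal L(gw)=z_A'g$. Hence
\[
\av{w\,\mathcal Ly}=z_A'\av y=(1-\av{wg})\av y .
\]
Moreover $\av{wy\,Sy}=\av y\av{wy}+O(\|y\|^2/q)$. Multiply the expansion of $\cE$ by $w$ and average.
\end{proof}

\subsection{Identification of the edge}
Take $\lambda=\lambda_c$, and root the universal cover. For a real, finitely supported $\varphi$ and a child $k$ of $i$, we have
\[
2\varphi_i\varphi_k/q\le\zeta_{ki}\varphi_i^2/d+\varphi_k^2/\zeta_{ki}.
\]
Summing over the edges and using \eqref{cavity} bounds the quadratic form of the cover by $z_A(\lambda_c)$. As trees are bipartite, $L\le z_A(\lambda_c)<3$.

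Conversely, let $\tilde g(z)$ be the diagonal Green function of the cover. The function $\lambda(z)=z-\av{\tilde g(z)}$ is analytic and increasing on $(L,6)$. For $z\in(5,6)$, the vector $\tilde g(z)$ is a solution of \eqref{aomoto} with entries in $(0,1/2]$. Lemma \ref{stab} with $\cE=0$ then gives $z_A(\lambda(z))=z$. As $z$ decreases, this identity persists while $\lambda(z)\ge\lambda_c$, and its derivative shows that $\lambda(z)\ne\lambda_c$. So $z>z_A(\lambda_c)$ for every $z\in(L,6)$, that is, $L\ge z_A(\lambda_c)$. This completes the proof of Proposition \ref{tree}.

\subsection{Adding edges}
For a vertex set $W$, let $\ell_W$ be the minimum of $r$ and the least positive length of a non-backtracking walk in $A$ from $W$ to $W$. Put $\varepsilon_W=N^\tau q^{-\ell_W}$. Counting paths and using Lemma \ref{graph} (iv), we get
\begin{equation}\label{epsav}
\av{\varepsilon_{\{i,j\}}^2\one(i\ne j)}\le N^{-1+4\tau}.
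\end{equation}

\begin{lemma}\label{pert}
Let $A$ and $A^+$ be tame, and mark the quantities of $A^+$ by a superscript $+$.

(i) If $A^+=A+ij$, then $|g^+-g|_2+|w^+-w|_2\le C/d$. The quantities $z_A$, $\lambda_c$ and $L$ change by $O(1/(Nd))$. With $x=g_ig_j/d$,
\begin{equation}\label{mobius}
g_i^+=\frac{g_i}{1-x}+O(\varepsilon_{\{i,j\}}),\qquad w_i^+=\frac{w_i+xw_j}{1-x}+O(\varepsilon_{\{i,j\}}).
\end{equation}

(ii) If $A^+$ is obtained by joining an isolated vertex $i$ to a set $\mathcal N$, then $|g^+-g|_2\le C$. The quantities $z_A$, $\lambda_c$ and $L$ change by $O(1/N)$, and
\[
1/g_i^+=z_A-\frac1d\sum_{k\in\mathcal N}g_k+O(\varepsilon_{\{i\}\cup\mathcal N}).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{stab} on $A$ with $v=g^+$. We have $|\cE|_1\le C/d$ in case (i) and $|\cE|_1\le C$ in case (ii). Together with Cauchy's estimates, this gives the norm bounds and the bounds on $z_A$, $\lambda_c$ and $L$.

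Let $W$ be the set of endpoints of the new edges, $\ell=\ell_W$, $y=g^+-g$ and $\delta_{kl}=\zeta^+_{kl}-\zeta_{kl}$. Then $|\delta_{kl}|\le C(|y_k|+|y_l|)$. For $k\notin W$, \eqref{cavity} gives
\[
|\delta_{kl}|\le\frac CN+\frac Cd\sum_{k'\sim k,\,k'\ne l}|\delta_{k'k}| .
\]
Starting from a vertex $a\in W$, we may iterate this $\ell-1$ times before meeting $W$ again. Hence
\[
\frac1d\sum_{k\sim a}|\delta_{ka}|\le C^\ell\big(N^{-1}+(S^\ell|y|)_a+(S^{\ell-1}|y|)_a\big).
\]
Since $|Sv|_1\le2|v|_1$ and $|Sv|_2\le C|v|_2/q+N^{-1/2}|v|_1$, each row of $S^\ell$ has Euclidean norm at most $C^\ell(q^{-\ell}+N^{-1/2})$. So the right side is at most $\varepsilon_W$.

Inserting this in \eqref{cavity} for $A^+$ gives $\zeta^+_{ki}=g_k+O(\varepsilon_W)$ for each new neighbour $k$ of $i$, and then the formulas for $g_i^+$. The formula for $w_i^+$ follows by differentiating in $\lambda$.
\end{proof}

\section{Proof of Proposition \ref{pruned}}\label{sec5}

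Let $\Omega$ be an event of probability at least $1-N^{-K}$ on which Lemmas \ref{graph} and \ref{weak} hold and $A$ is tame. In this section $\E$ denotes expectation restricted to $\Omega$.

A pair $i\ne j$ is \emph{admissible} if the indicator in \eqref{add} equals one and $\cA+ij\in\Omega$. Put $\chi_{ij}=1/(1-p)$ for admissible pairs and $\chi_{ij}=0$ otherwise. For an admissible pair, $X^+$ is the value of $X$ at $\cA+ij$, and $\nabla X=X^+-X$. By \eqref{add} and Lemma \ref{graph} (i),
\begin{equation}\label{ibp}
\E\frac1{Nd}\sum_{i,j}A_{ij}X_{ij}=\E\av{\chi_{ij}X_{ij}^+},\qquad\av{|\chi_{ij}-1|}\le\theta^2N^{-50\tau},
\end{equation}
up to exceptional events of probability at most $N^{3-K}$. All variables below are bounded by powers of $N$ that do not depend on $K$. We choose $K$ large, depending on the moments under consideration, and omit the resulting errors $O(N^{-10})$.

\subsection{First estimates}
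Fix $\omega\in\mathbf D$ and let $\eta=|\im z|\asymp\theta^2$. By Lemma \ref{weak}, $\lambda_G=1+o(1)$. From now on $g$ and $w$ are evaluated at $\lambda_G$. Define
\[
y=\bG-g,\qquad P=\theta^{-2}\av y=\theta^{-2}\big(z-z_A(\lambda_G)\big),\qquad I=|\im s|,
\]
\[
U=(|\omega|+|P|)^{1/2},\qquad\Lambda=(|\omega|^{2/3}+|P|^2)^{1/2},\qquad\Upsilon=\Lambda^{1/2}+\|y\|/\theta .
\]
We claim that
\begin{equation}\label{star}
P=\omega-(1+o(1))s^2,\qquad|s|\le CU,\qquad IU\le C\Lambda,\qquad c\Lambda^{1/2}\le U\le C\Lambda^{3/2}.
\end{equation}
Near $\lambda_c$ we can write $z_A-L=\varphi^2$, with $\varphi$ analytic, real on the real axis, and $\varphi'=1+o(1)$. Then $t=\varphi(\lambda_G)/\theta$ satisfies $t^2=\omega-P$, $t=(1+o(1))s$ and $|\im t|\asymp I$. Only the bound on $IU$ needs comment. If $|P|\ge|\omega|/2$ or $|\omega|\le4C_0$, then $IU\le CU^2\le C\Lambda$. Otherwise $|\re t|\ge cU$, and we use $2|\re t\,\im t|\le C_0+|P|$. In particular, $I\le C\Lambda^{1/2}$ and $I\le C\Lambda|\omega|^{-1/2}$.

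Let $\Psi_i^2=N^{-1}\sum_j|G_{ij}|^2$, which equals $|\im G_{ii}|/(N\eta)$ by Ward's identity, and let $\Psi_{ij}^2=\Psi_i^2+\Psi_j^2+\av{\Psi^2}$. Then
\begin{equation}\label{psi}
\av{\Psi^2}\le C\theta^2I,\qquad \frac cN\le\Psi_i^2\le C\min\{\theta,N^\tau\theta^2I\},\qquad\|\Psi^2\|\le C\theta^2\Upsilon .
\end{equation}
The last bound uses $|\im g_i|\le C|\im\lambda_G|=C\theta I$.

For an admissible pair, let $\hat G=(z-H^+)^{-1}$ be the new Green function at the old value of $z$. Inverting a $2\times2$ matrix gives
\begin{equation}\label{two}
\hat G_{ii}=\frac{G_{ii}}Q,\quad\hat G_{ij}=\frac{G_{ij}+(G_{ii}G_{jj}-G_{ij}^2)/q}Q,\quad Q=\Big(1-\frac{G_{ij}}q\Big)^2-\frac{G_{ii}G_{jj}}d .
\end{equation}
By the resolvent identity, the $k$th column of $\hat G$ has Euclidean norm at most $C\sqrt N(\Psi_k+\Psi_{ij})$. Since $|\nabla z|\le C/(Nd)\ll\eta$,
\begin{equation}\label{shift}
|G^+_{kl}-\hat G_{kl}|\le Cd^{-1}(\Psi_k+\Psi_{ij})(\Psi_l+\Psi_{ij}).
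\end{equation}
Expanding $\tr\hat G$ to second order, we obtain
\begin{equation}\label{ds}
\theta\nabla s=-\frac{2(G^2)_{ij}}{qN}+O(\Psi_{ij}^2/d),\qquad|\nabla\lambda_G|+\theta|\nabla s|\le C\Psi_{ij}^2/q .
\end{equation}
As $|z_A'|\le C\theta U$ between $\lambda_G$ and $\lambda_G^+$, Lemma \ref{pert} and \eqref{star} give
\begin{equation}\label{dP}
|\nabla P|\le\frac{C\theta}d+\frac{CU\Psi_{ij}^2}{q\theta}\le CN^\tau\theta\Lambda .
\end{equation}

A \emph{weight} is a variable $\Xi$ with $c\le\Xi\le N^C$ and $|\nabla\Xi|\le CN^\tau\theta\,\Xi$ for all admissible pairs. By \eqref{dP}, products of fixed nonnegative powers of variables $\Lambda$, at any points of $\mathbf D$, are weights. Given a weight, we set
\[
\mathfrak m=\E\Lambda\Xi,\qquad[X]=\sup\frac{|X|}\Xi+\sup\frac{|\nabla X|}{N^\tau\theta\,\Xi},
\]
with suprema over $\Omega$ and over admissible pairs.

\subsection{The error in Aomoto's equations}
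Apply Lemma \ref{stab} with $v=\bG$ and $\lambda=\lambda_G$. Since $zG=1+HG$, the error is
\[
\cE_i=\frac1q\sum_{j\sim i}R_{ij},\qquad R_{ij}=G_{ij}-\frac{f(G_{ii}G_{jj})}q .
\]

\begin{lemma}\label{second}
For every weight, $\E\|\cE\|^2\Xi\le C\theta^2\mathfrak m$. Consequently $\E\Upsilon^2\Xi\le C\mathfrak m$.
\end{lemma}

\begin{proof}
Put $\xi_{ij}=q^{-1}\sum_{k\sim i,\,k\ne j}G^{(i)}_{kj}$ and $Z_i=q^{-1}\sum_{j\sim i}\xi_{ij}$. Schur's formula gives
\[
G_{ii}\xi_{ij}=G_{ij}-A_{ij}(G_{ii}G_{jj}-G_{ij}^2)/q .
\]
For $j\sim i$, the relation $f+f^2/d=x$ turns this into
\begin{equation}\label{Rxi}
R_{ij}=\frac{G_{ii}\xi_{ij}}{1+G_{ij}/q+f(G_{ii}G_{jj})/d}.
\end{equation}
Hence $\|\cE\|^2\le C\|Z\|^2+C(Nd)^{-1}\sum_{i,j}A_{ij}|\xi_{ij}|^2$.

At fixed $z$, adding the edge $ij$ does not change $\xi_{ij}=G_{ij}/G_{ii}$, and it increases $Z_i$ by $2\xi_{ij}/q$. By \eqref{shift}, therefore,
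\[
\xi_{ij}^+=\frac{G_{ij}}{G_{ii}}+O(N^\tau\theta^2I),\qquad Z_i^+=Z_i+\frac{2G_{ij}}{qG_{ii}}+O(qN^\tau\theta^2I).
\]
With \eqref{ibp} and \eqref{psi}, the first formula bounds the contribution of $\sum A_{ij}|\xi_{ij}|^2$ by $C\theta^2\mathfrak m$. For $Z$ we get
\[
\E\|Z\|^2\Xi=q\,\E\av{\chi_{ij}\xi^+_{ij}\overline{Z_i^+}\Xi^+}
=q\,\E\Big\langle\frac{G_{ij}}{G_{ii}}\overline{Z_i}\Big\rangle\Xi+O\Big(\E\big(\theta\Lambda^{1/2}\|Z\|+\theta^2\Lambda\big)\Xi\Big).
\]
Here we removed $\chi_{ij}$ by \eqref{ibp} and Cauchy--Schwarz.

The identity $(z-q)G\one=\one+qG(S-\mathbf e\mathbf e^*)\one$ gives $\|G\one\|\le C/(q\eta)$. Summing first over $j$, the main term is thus at most $C\theta\,\E\|Z\|\Xi$. Cauchy--Schwarz now yields $\E\|Z\|^2\Xi\le C\theta^2\mathfrak m$. The second claim follows from Lemma \ref{stab}.
\end{proof}

\subsection{An isotropic estimate}
The entries of $A$ are not centred, and this produces bilinear forms $\Gamma(u,v)=N^{-1}u^TGv$ in vectors that depend on the graph. Let $m_0=100/\kappa$, and let $\mathcal U$ be the set of vectors
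\[
u^{a,e}=w^e(g/m_0)^a,\qquad a\in\{0,1,2,\dots\},\quad e\in\{0,1\}.
\]
Their entries are bounded and Lipschitz in $(g_i,w_i)$, uniformly in $a$.

\begin{lemma}\label{iso}
Let $\cM$ be the supremum of $|\E\,\Gamma(u,v)X|$ over $u\in\mathcal U$, $v\in\mathcal U\cup\overline{\mathcal U}$ and $[X]\le1$. Then $\cM\le N^{1/6+3\tau}\mathfrak m$.
\end{lemma}

\begin{proof}
Clearly $\cM$ is finite. Let $\psi=Gv$. Ward's identity gives $\|\psi\|^2=|\im\Gamma(\bar v,v)|/\eta$, and this imaginary part has a fixed sign. As $\Gamma$ is symmetric,
\begin{equation}\label{wardM}
\E\|\psi\|^2\Xi\le C\theta^{-2}\cM .
\end{equation}
For $k\ne i$ let $\psi^{(i)}_k=(G^{(i)}v)_k=\psi_k-G_{ki}\psi_i/G_{ii}$. Schur's formula gives $\psi_i=G_{ii}(v_i+q^{-1}\sum_{k\sim i}\psi_k^{(i)})$. By \eqref{ibp}, applied to the pair $ik$,
\begin{equation}\label{iso1}
\E\,\Gamma(u,v)X=q\,\E\av{\chi_{ik}u_i^+G_{ii}^+\psi_k^{(i)+}X^+}+O(\mathfrak m).
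\end{equation}

The quantity $\psi^{(i)}_k$ depends on the edge $ik$ only through $z$ and $v$. We have $|\nabla z|\le C/N$ and $|\nabla v|_2\le C(1+\sqrt N|\nabla\lambda_G|)$. The $k$th column of $G^{(i)}$ has norm at most $C\sqrt N(\Psi_i+\Psi_k)$. Hence, by \eqref{psi} and \eqref{ds},
\[
\psi_k^{(i)+}=\psi_k+O\Big(|G_{ik}||\psi_i|+N^\tau\theta\Lambda^{1/2}(\|\psi\|+|\psi_i|)+N^{1/6+\tau}\Lambda\Big).
\]
Let $u=u^{a,e}$ and $x=g_ig_k/d$. By \eqref{mobius} and \eqref{two}, we can replace $u_i^+G_{ii}^+$ by
\[
F_{ik}=\Big(\frac{w_i+xw_k}{1-x}\Big)^em_0^{-a}\Big(\frac{g_i}{1-x}\Big)^{a+1}.
\]
The error is $O(\varepsilon_{\{i,k\}}+|G_{ik}|+|y_i|+|y_k|+N^\tau\theta^2I)$, whose root mean square is at most $C\theta\Upsilon$ by \eqref{epsav}. We also replace $\chi_{ik}$ by $1$ and $X^+$ by $X$. By Lemma \ref{second} and \eqref{wardM}, the total error in \eqref{iso1} is at most
\[
CqN^\tau\,\E\big(N^{1/6}\Lambda+\theta\Upsilon\|\psi\|\big)\Xi\le\mathcal R:=N^{2\tau}\big(N^{1/6}\mathfrak m+\sqrt{\mathfrak m\cM}\big).
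\]

The function $F_{ik}$ is affine in $w_k$. It is analytic and bounded for $|g_i|\le8/\kappa$ and $|g_k|\le\kappa d/16$, uniformly in $a$. Expanding in $g_k$ gives
\[
\frac1N\sum_iF_{ik}=\av{ug}+\sum_{a'\ge1}\sum_{e'=0,1}c_{a'e'}u_k^{a',e'},\qquad|c_{a'e'}|+\theta^{-1}|\nabla c_{a'e'}|\le(C/d)^{a'}.
\]
The bound on $\nabla c_{a'e'}$ holds because the coefficients are averages of Lipschitz functions of $(g_i,w_i)$, and $\|\nabla g\|+\|\nabla w\|\le C\theta$. So $[c_{a'e'}X]\le(C/d)^{a'}$, and
\[
\E\,\Gamma(u,v)X=q\,\E\av{ug}\Gamma(\one,v)X+O(\cM/q+\mathcal R).
\]
Use this first with $u=\one$ and with $X/(\av g-1/q)$ in place of $X$. It gives $q\,\E\,\Gamma(\one,v)X=O(\cM/q+\mathcal R)$ whenever $[X]\le C$. For general $u$ it then gives $\cM\le C\cM/q+C\mathcal R$, which implies the claim.
\end{proof}

\subsection{The main identity}

\begin{lemma}\label{master}
If $[X]\le C$, then
\[
\E PX=\theta^{-2}\,\E\Big[\av{w_iG_{ij}^2}X+q\big\langle\chi_{ij}\big(w_i+O(1/q)\big)G_{ij}\nabla X\big\rangle\Big]+O(\mathfrak m/q).
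\]
\end{lemma}

\begin{proof}
By Lemmas \ref{stab} and \ref{second} and by \eqref{ibp},
\[
\E PX=\theta^{-2}q\,\E\av{\chi_{ij}w_i^+R_{ij}^+(X+\nabla X)}+O(\mathfrak m/q).
\]
Put $t=G_{ij}/q$ and $\tilde x=G_{ii}G_{jj}/d$. By \eqref{two}, the right side of \eqref{Rxi} for $\hat G$ equals $G_{ij}/(1-t+\tilde x+O(|t\tilde x|))$. With \eqref{shift}, this gives
\[
R_{ij}^+=\frac{G_{ij}}{1+\tilde x}+\frac{G_{ij}^2}q+O\Big(\frac{|G_{ij}|^2+\Psi_{ij}^2}d\Big).
\]
Since $w_i^+=w_i+O(1/d)$, the term containing $\nabla X$ has the stated form.

In the term containing $X$, replace $\tilde x$ by $x=g_ig_j/d$. This changes $R_{ij}^+$ by $O(|G_{ij}|(|y_i|+|y_j|)/d)$. By \eqref{mobius} and \eqref{ds},
\[
w_i^+=\frac{w_i+xw_j}{1-x}+O(\varepsilon_{\{i,j\}}+N^\tau\theta^2I).
\]
Using \eqref{epsav}, \eqref{ibp}, \eqref{psi} and the symmetry of $G$, we obtain
\[
q\av{\chi_{ij}w_i^+R_{ij}^+}=q\Big\langle\frac{w_iG_{ij}}{1-x}\Big\rangle+\av{w_iG_{ij}^2}+O(\theta^2\Upsilon^2/q).
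\]
The error is handled by Lemma \ref{second}. The first term equals $qN^{-1}\sum_{a\ge0}(m_0^2/d)^a\,\Gamma(u^{a,1},u^{a,0})$. By Lemma \ref{iso}, it contributes at most $CqN^{-1/6+3\tau}\mathfrak m\le\mathfrak m/q$ to $\E PX$.
\end{proof}

\subsection{Conclusion of the proof}
Fix $n\ge2$, and apply Lemma \ref{master} with $X=\bar P\Lambda^{n-2}$ and $\Xi=\Lambda^{n-1}$. We have $\theta^{-2}|\av{w_iG_{ij}^2}|\le C\Lambda^{1/2}$ and $|\nabla X|\le C\Lambda^{n-2}|\nabla P|$. By \eqref{star}, \eqref{psi} and \eqref{dP},
\[
\theta^{-2}q\av{\chi_{ij}|G_{ij}||\nabla P|}\le C\sqrt I\,(1+U\Upsilon)\le C\Lambda^{5/4}\Upsilon\le C\Lambda^{3/4}\Upsilon^2 .
\]
Lemma \ref{second} therefore gives
\[
\E\Lambda^n\le|\omega|^{2/3}\E\Lambda^{n-2}+C\E\Lambda^{n-1/4}+Cq^{-1}\E\Lambda^n .
\]
By Young's inequality,
\begin{equation}\label{moments}
\E\Lambda^n\le C|\omega|^{n/3}.
\end{equation}
This proves part (ii) of the proposition, with $Y=C|\omega|^{-1/3}\Upsilon^2$.

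If some $x_k$ lies in $[j,j+1]$, then $I\ge1/2$ at $\omega=j+\mathrm i$. Since $I\le C\Lambda j^{-1/2}$, \eqref{moments} with $n=12$ bounds the probability of this event, within $\Omega$, by $Cj^{-2}$. Summing over $j$ proves the second claim of part (i).

Finally, fix $\omega,\omega_1,\dots,\omega_n\in\mathbb C\setminus\mathbb R$, and let a subscript $l$ denote evaluation at $\omega_l$. Apply Lemma \ref{master} with $X=\prod_ls_l$ and $\Xi=\prod_l\Lambda_l$. By \eqref{ds},
\[
\nabla X=\sum_l\Big(-\frac{2(G_l^2)_{ij}}{q\theta N}+O\Big(\frac{\Psi_{l,ij}^2}{d\theta}\Big)\Big)\prod_{l'\ne l}s_{l'}+O(N^{2\tau}\theta^2\Xi).
\]
By \eqref{psi}, Lemma \ref{second} and \eqref{moments}, both errors contribute $o(1)$.

We may replace $\chi_{ij}$ by $1$, using \eqref{ibp}. We may also replace $w_i+O(1/q)$ by $1$, because $\|w-1\|=o(1)$ and
\[
\frac1N\sum_j|G_{ij}|^2=\Psi_i^2,\qquad\frac1{N^2}\sum_j|G_{ij}||(G_l^2)_{ij}|\le C\theta\,\Psi_i\Psi_{l,i}.
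\]
The remaining terms are traces:
\[
\theta^{-2}\av{G_{ij}^2}=s'(\omega)-\theta,\qquad-\frac{\tr GG_l^2}{\theta^3N^3}=\partial_{\omega_l}\frac{s(\omega)-s(\omega_l)}{\omega-\omega_l}.
\]
Since $P=\omega-(1+o(1))s^2$, equation \eqref{loop} holds up to $o(1)$.

Nevanlinna functions with bounded value at $\mathrm i$ form a compact set, so \eqref{moments} gives tightness. Every limit point is particle-generated, because vague limits of counting measures are counting measures. By \eqref{moments} it has all moments, and by uniform integrability it satisfies \eqref{loop}. Theorem \ref{BHthm} completes the proof of Proposition \ref{pruned}.

\section{Proof of Proposition \ref{llt}}\label{sec6}

In this section $g=g(\lambda_c)$. Let $\pi$ be the empirical law of its entries, and $\phi(t)=\av{e^{\mathrm it(g-\bar g)}}$. For a tame graph, \eqref{gexp} shows that the empirical law of $q(g_i-\bar g)$ converges to $\mathcal N(0,1)$ with its second moment. Hence
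\begin{equation}\label{low}
|\phi(t)|\le e^{-ct^2/d}\quad(|t|\le q),\qquad\phi(t)^n\to e^{-t^2}\quad(t\text{ fixed},\ n/d\to2).
\end{equation}
We measure the regularity of $\pi$ on the scale $\ell$ by
\[
\mathcal Y(\ell)=1+\frac{\av{\one(|g_i-g_j|\le\ell)}}{q\ell}.
\]
For a partition of $\mathbb R$ into cells of length $\ell$, the numerator is comparable to the sum of the squared masses of the cells. In particular $\mathcal Y(3\ell)\le C\mathcal Y(\ell)$.

\subsection{From regularity to the local limit theorem}

\begin{lemma}\label{sums}
Let the graph be tame. Suppose that $t_0=q$, or that $t_0=d^{-1/5}/\ell$ and $\mathcal Y(\ell)\le Cd^{1/10}$. Then \eqref{llt1} holds for $1/t_0\le|\cJ|\le1$, and \eqref{llt2} holds if also $t_0|\cJ|\to\infty$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{high}
\int_{q\le|t|\le t_0}|\phi(t)|^n\,\mathrm dt\to0\qquad(n\ge d/30).
\end{equation}
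Only the second case needs proof. Write $\mathcal Y=\mathcal Y(\ell)$. Integrating $|\phi|^2$ against a Fej\'er kernel gives $\int_{|t|\le1/\ell}|\phi|^2\le Cq\mathcal Y$.

Let $q\le|t|\le t_0$ and $\delta=c/\mathcal Y$. By Chebyshev's inequality, $\pi$ gives mass at least $3/4$ to an interval of length $C/q$. Consider the points $u$ of this interval for which $tu$ is within $\delta$ of a given angle, modulo $2\pi$. Since $\delta/|t|\ge\ell$, they are covered by $C\delta/(q\ell)$ cells. By Cauchy--Schwarz their mass is at most $C\sqrt{\delta\mathcal Y}$, which is at most $1/4$ for small $c$. Thus $|\phi(t)|\le1-c'/\mathcal Y^2$, and \eqref{high} follows.

By \eqref{low}, \eqref{high} and Esseen's concentration inequality, $\mathbf P(\Sigma_n\in\cJ)\le C|\cJ|$ for $n\ge d/30$. To obtain \eqref{llt1}, split $\Sigma_n$ into two halves. If $\Sigma_n\in\cJ$, one half deviates from its mean by at least $j/2$. Its summands and its variance are bounded, so Bennett's inequality bounds the probability of this by $Ce^{-cj\log(1+j)}$. Condition on that half and apply the previous bound to the other.

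Finally, if $n/d\to2$, then $\int_{|t|\le t_0}|\phi(t)^n-e^{-t^2}|\,\mathrm dt\to0$. The indicator of $\cJ$ has a majorant and a minorant with Fourier support in $[-t_0,t_0]$ and $L^1$ error $O(1/t_0)$. Fourier inversion gives \eqref{llt2}.
\end{proof}

\subsection{Induction on the scale}
Proposition \ref{llt} follows from Lemma \ref{sums} and the next lemma, applied at its smallest scale.

\begin{lemma}
With probability $1-o(1)$, we have $\mathcal Y(q^{-m})\le d^{1/10}$ for all integers $m\ge3$ such that $q^{-m}\ge N^{-1/3+2\tau}$.
\end{lemma}

\begin{proof}
Let $\ell=q^{-m}$ and $\mathcal Y=\mathcal Y(\ell)$. For $a\ge1$ let $\mathcal B_a=\{\mathcal Y(q\ell)\le ad^{1/10}\}$; for $m=3$ let $\mathcal B_a$ be the whole space. Expectations are restricted to the very high probability event on which Lemma \ref{graph} holds and $A$ and all $A^{(i)}$ are tame. We claim that for fixed $a$ and $k\ge1$,
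\begin{equation}\label{rec}
\E\mathcal Y^k\one_{\mathcal B_a}\le C\,\E\mathcal Y^{k-1}\one_{\mathcal B_{Ca}}+1.
\end{equation}
Twenty iterations and Markov's inequality then give $\P(\mathcal Y>d^{1/10},\mathcal B_1)\le Cd^{-2}$. There are at most $\log N$ values of $m$, so the lemma follows.

To prove \eqref{rec}, note that $|g-g^{(i)}|_2\le C$ by Lemma \ref{pert} (ii). Here $g^{(i)}$ is taken at its own critical point. So at most $C\ell^{-2}\le N\ell$ entries move by more than $\ell$ when the edges at $i$ are deleted. Consequently $\mathcal Y(\ell)$ and $\mathcal Y(q\ell)$ change by bounded factors.

Write one factor $\mathcal Y$ as an average over pairs $(i,j)$. Discard the vertices $i$ that are hubs or adjacent to a hub, and the vertices $j$ that move by more than $\ell$. This costs $O(1)$ in that factor. For the remaining $i$, the graph $A^{(i)}$ equals the pruned version of $\cA^{(i)}$, which is independent of the neighbourhood $\mathcal N$ of $i$ in $\cA$. We may replace $\mathcal Y^{k-1}\one_{\mathcal B_a}$ by the corresponding function of this graph, at the cost of constants. We may also require this graph to be tame, and $\cA^{(i)}$ to satisfy Lemma \ref{graph} (i).

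Condition on $\cA^{(i)}$. By Lemma \ref{pert} (ii), if $|g_i-g_j^{(i)}|\le2\ell$, then one of the following two events occurs.

The first is $\varepsilon_{\{i\}\cup\mathcal N}>\ell$. It requires a non-backtracking walk from $\mathcal N$ to $\mathcal N$ of some length $\ell'$ with $d^{\ell'}\le N^{2\tau}\ell^{-2}$. By counting paths and Lemma \ref{graph} (iv), its probability is at most $N^{-1+4\tau}\ell^{-2}\le\ell$.

The second is that $\sum_{l\in\mathcal N}g^{(i)}_l$ lies in an interval of length $Cd\ell$ determined by $\cA^{(i)}$ and $j$. Up to an error $O(d^2/N)$, we may sample $\mathcal N$ with replacement and assume $d/10\le|\mathcal N|\le10d$. Each value of $|\mathcal N|$ has probability at most $C/q$. Lemma \ref{sums} applies, with $t_0=q$ if $m=3$ and with $t_0=d^{-1/5}/(q\ell)$ otherwise; in both cases $d\ell\ge1/t_0$. Summing \eqref{llt1} over the value of $|\mathcal N|$ bounds the probability by $Cq\ell$.

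Thus the factor $\mathcal Y$ contributes only a constant. It remains to return from $\cA^{(i)}$ to $\cA$. With conditional probability at least $1/2$, the vertex $i$ is neither a hub nor adjacent to one, and the comparison above applies in reverse. This proves \eqref{rec}.
\end{proof}

\appendix
\section{Proof of Lemmas \ref{graph} and \ref{weak}}\label{app}

\begin{proof}[Proof of Lemma \ref{graph}]
(i) The first claim is Chernoff's bound. For fixed $m$, the probability that $m$ given vertices all have degree at least $\hat d$ is at most $\P(\mathrm{Bin}(N,p)\ge\hat d-m)^m$. The second claim follows from Markov's inequality for the $m$th moment.

(ii) For $d\ge\log N$ we have $\|\cA-\E\cA\|\le Cq$ with very high probability \cite[Theorem 5.2]{LR}. Restrict to $V^c$. The resulting change of $d\,\mathbf e\mathbf e^*$ has norm $O(d\sqrt{|V|/N})$.

(iii) Consider the empirical average of a function of the degrees of $\cA$ that is bounded by a power of $d$. It is within $N^{-1/4}$ of its mean with very high probability, by concentration of the number of edges and Azuma's inequality given that number. Pruning changes only $O(d|V|)$ degrees. The claim follows from the central limit theorem for the binomial law.

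(iv) Stop the walk at its first self-intersection. We obtain a simple path of length less than $\ell$, together with an edge from its last vertex to an earlier one. Let $n_\ell$ be the number of vertices that start such a configuration. Adding an edge increases $n_\ell$ by at most $4(2d)^\ell$. There are at most $N(2d)^\ell$ such paths. Applying \eqref{add} to the closing edge gives
\[
\E n_\ell^m\le2d\ell(2d)^\ell\,\E\big(n_\ell+4(2d)^\ell\big)^{m-1}.
\]
So $\E n_\ell^m\le(N^{o(1)}d^\ell)^m$ for each fixed $m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
We use the bootstrap in $\eta=\im z$, as in \cite{HKM,ADK3}. Let $|\re z-2|\le\delta$ and $N^{-1+\tau}\le\eta\le\delta$. Suppose that
\begin{equation}\label{boot}
\max_{i,j}|G_{ij}|\le C_1,\qquad\min_i|G_{ii}|\ge1/C_1,\qquad C_1=20/\delta .
\end{equation}
At $\eta=\delta$ this holds deterministically, since $(H^2)_{ii}\le2$.

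Under \eqref{boot}, the entries of $G^{(i)}$ are bounded. By Ward's identity, each of its columns has at most $CN^{1-\tau/2}$ entries larger than $N^{-\tau/4}$. By \eqref{row}, only $O(1)$ of these are indexed by neighbours of $i$. The identity $G_{ij}=G_{ii}q^{-1}\sum_{k\sim i}G^{(i)}_{kj}$ then gives $|G_{ij}|\le C/q$ for $i\ne j$. The same bound follows for the off-diagonal entries of $G^{(i)}$, and $G^{(i)}_{kk}=G_{kk}+O(1/d)$ for $k\ne i$. Using \eqref{row} again for the off-diagonal part of Schur's formula, we get
\begin{equation}\label{schur}
1/G_{ii}=z-(S\bG)_i+O(1/q).
\end{equation}

By Lemma \ref{graph} (ii), $\|\lambda_G\bG-1\|\le C/q$. Averaging gives $\lambda_G(z-\lambda_G)=1+O(1/q)$. Hence
\[
|\lambda_G-1|\le2|z-2|^{1/2}+Cq^{-1/2},\qquad\|\bG-\uG\|\le C/q .
\]
Apply \eqref{row} to $a_k=|G^{(i)}_{kk}-\uG^{(i)}|$. Then \eqref{schur} becomes $1/G_{ii}=z-\alpha_i\uG+o(1)$. For small $\delta$, its modulus lies in $[\kappa/2,3]$, because $\alpha_i\le2-\kappa$. So \eqref{boot} improves to the same bound with $C_1/2$.

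All the uses of \eqref{row} hold simultaneously on an $N^{-10}$-net with very high probability. Lipschitz continuity in $z$ propagates the bounds to the whole domain, which proves the first three claims.

Taking $\eta=N^{-1+\tau}$ shows that unit eigenvectors with eigenvalue in $[2-\delta,2+\delta]$ have squared entries at most $CN^{-1+\tau}$. If $|\re z-2|\le\delta/2$, the other eigenvalues contribute $O(\eta)$ to $|\im G_{ii}|$, while $|\im\uG|\ge c\eta$. This gives the last claim.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{ADK1} J. Alt, R. Ducatez and A. Knowles, \emph{Extremal eigenvalues of critical Erd\H{o}s--R\'enyi graphs}, Ann. Probab. 49 (2021).
\bibitem{ADK2} J. Alt, R. Ducatez and A. Knowles, \emph{Delocalization transition for critical Erd\H{o}s--R\'enyi graphs}, Comm. Math. Phys. 388 (2021).
\bibitem{ADK3} J. Alt, R. Ducatez and A. Knowles, \emph{The completely delocalized region of the Erd\H{o}s--R\'enyi graph}, arXiv:2109.03227.
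\bibitem{ADK4} J. Alt, R. Ducatez and A. Knowles, \emph{Poisson statistics and localization at the spectral edge of sparse Erd\H{o}s--R\'enyi graphs}, Ann. Probab. 51 (2023).
\bibitem{ADK5} J. Alt, R. Ducatez and A. Knowles, \emph{Localized phase for the Erd\H{o}s--R\'enyi graph}, Comm. Math. Phys. 405 (2024).
\bibitem{Ao} K. Aomoto, \emph{Algebraic equations for Green kernel on a tree}, Proc. Japan Acad. Ser. A 64 (1988).
\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. 33 (2005).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022).
\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin, \emph{Spectral statistics of Erd\H{o}s--R\'enyi graphs II}, Comm. Math. Phys. 314 (2012).
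\bibitem{GK} J. Garza-Vargas and A. Kulkarni, \emph{Spectra of infinite graphs via freeness with amalgamation}, arXiv:1912.10137.
\bibitem{He} Y. He, \emph{Bulk eigenvalue fluctuations of sparse random matrices}, arXiv:1904.07140.
\bibitem{HK} Y. He and A. Knowles, \emph{Fluctuations of extreme eigenvalues of sparse Erd\H{o}s--R\'enyi graphs}, arXiv:2005.02254.
\bibitem{HKM} Y. He, A. Knowles and M. Marcozzi, \emph{Local law and complete eigenvector delocalization for supercritical Erd\H{o}s--R\'enyi graphs}, arXiv:1808.09437.
\bibitem{HLY} J. Huang, B. Landon and H.-T. Yau, \emph{Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H{o}s--R\'enyi graphs}, arXiv:1712.03936.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.
\bibitem{HY} J. Huang and H.-T. Yau, \emph{Edge universality of sparse random matrices}, arXiv:2206.06580.
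\bibitem{Lee} J. Lee, \emph{Higher order fluctuations of extremal eigenvalues of sparse random matrices}, arXiv:2108.11634.
\bibitem{LS} J. O. Lee and K. Schnelli, \emph{Local law and Tracy--Widom limit for sparse random matrices}, arXiv:1605.08767.
\bibitem{LR} J. Lei and A. Rinaldo, \emph{Consistency of spectral clustering in stochastic block models}, Ann. Statist. 43 (2015).
\bibitem{TY} K. Tikhomirov and P. Youssef, \emph{Outliers in spectrum of sparse Wigner matrices}, Random Structures Algorithms 58 (2021).
\end{thebibliography}}

\end{document}
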